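\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,dsfont}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\1{\mathds 1}
\newcommand\cO{\mathcal O}
\newcommand\cR{\mathcal R}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cD{\mathcal D}
\newcommand\cB{\mathcal B}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\tn[1]{|\!|\!|#1|\!|\!|}
\renewcommand\epsilon{\varepsilon}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\vol}{Vol}

\title{Sharp Weyl laws with H\"older continuous metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

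\begin{document}

\begin{abstract}
We study Weyl's law on a closed $n$-dimensional manifold whose metric is merely H\"older continuous. We show that the remainder is $\cO(\lambda^{n-1})$, as for smooth metrics, if the H\"older exponent exceeds $3/4$ for $n\ge3$ and $(\sqrt7-1)/2$ for $n=2$. For surfaces this exponent is optimal. In higher dimensions the estimate can fail below the exponent $2/3$. The proof rests on a quantum velocity averaging estimate and does not use geodesics.
\end{abstract}

\maketitle

\section{Introduction and main results}

How rough can a Riemannian metric be before the sharp remainder estimate in Weyl's law breaks down? We determine the critical H\"older exponent for surfaces, and we show that it is less than one in every dimension.

Let $M$ be a smooth compact manifold of dimension $n\ge2$ without boundary, $g$ a Riemannian metric and $\rho$ a positive function on $M$, both continuous. Let $-\Delta_{g,\rho}$ be the operator in $L^2(M,\rho\,dv_g)$ with quadratic form $\int_M|du|_g^2\,\rho\,dv_g$. For $\rho=1$ this is the Laplace--Beltrami operator $-\Delta_g$. We write $N(E,A)$ for the number of eigenvalues $\le E$ of an operator $A$. The \emph{sharp Weyl law} is the assertion that
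\begin{equation}\label{eq:weyl}
N(\lambda^2,-\Delta_{g,\rho})=\frac{\omega_n}{(2\pi)^n}\vol_g(M)\,\lambda^n+\cO(\lambda^{n-1})\qquad\text{as }\lambda\to\infty,
\end{equation}
where $\omega_n$ is the volume of the unit ball. For smooth coefficients it is due to Levitan \cite{Le}, Avakumovi\'c \cite{Av} and H\"ormander \cite{Ho}, and the round sphere shows that the remainder is best possible. Put
$$
\alpha_2=\frac{\sqrt7-1}2=0.8228\ldots,\qquad \alpha_n=\frac34\quad\text{for }n\ge3 .
$$

\begin{theorem}[Sharp Weyl law for H\"older metrics]\label{thm:main}
If $g$ and $\rho$ are of class $C^\alpha$ for some $\alpha>\alpha_n$, then \eqref{eq:weyl} holds.
\end{theorem}

\begin{theorem}[Violation of the sharp Weyl law]\label{thm:counter}
Every closed surface carries a metric $g$ that is of class $C^\alpha$ for all $\alpha<\alpha_2$ and for which \eqref{eq:weyl} fails with $\rho=1$. For $n\ge3$ the same is true with $2/3$ in place of $\alpha_2$.
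\end{theorem}

Thus $\alpha_2$ is the critical exponent for surfaces. For $n\ge3$ we only locate the critical exponent in $[2/3,3/4]$, and we do not decide the endpoint case in any dimension.

Let us compare these results with earlier work. Frank and Sabin \cite{FS} investigated the stability of \eqref{eq:weyl} and of its pointwise version under singular potentials in three dimensions; see also \cite{HS,HZ,HWZ}. Their method requires $g\in C^4$, and they discuss how much of this regularity is needed. Remainder estimates for rough coefficients were studied by M\'etivier \cite{Me}, among others. The sharp remainder was obtained by Zielinski \cite{Z1} for $C^{1,1}$ coefficients, by Ivrii \cite{Iv} for $C^{1,\alpha}$ coefficients, and by Bronstein and Ivrii \cite{BI} when the first derivatives have a logarithmic modulus of continuity. For $C^\alpha$ coefficients with $\alpha<1$, the estimates that we know of gain at most a factor $\lambda^{-\alpha}$ over the leading term; see \cite{Z2,BI}. These limits are inherent in an approach that replaces $g$ by a mollification and estimates the difference by the variational principle, since mollifying at the scale of a wavelength already changes $g$ by $\lambda^{-\alpha}$.

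There are further reasons to expect trouble below Lipschitz regularity. There is no geodesic flow, and waves can be trapped on small scales \cite{SS,CZ}. In the range of Theorem \ref{thm:main}, however, trapping affects only $\cO(\lambda^{n-1})$ states. Our proof therefore works with Schatten norms, which disregard such exceptional states, rather than with operator norms.

\begin{remark}[Singular potentials]
If $n\ge3$ and $g\in C^\alpha$ with $\alpha>3/4$, then \eqref{eq:weyl} also holds for $-\Delta_g+V$ with real $V\in L^{n/2}(M)$. Indeed, following \cite[Sec.~6.3]{FS}, one borrows a fraction $\delta$ of the kinetic energy and uses the Cwikel--Lieb--Rozenblum inequality. This changes the counting function by $\cO(\lambda^{n-1}+\delta\lambda^n+\delta^{-n/2})$, and one takes $\delta=1/\lambda$.
\end{remark}

We now describe the proof of Theorem \ref{thm:main}. Near a point of the energy surface we use one coordinate as a time variable, as Smith does in \cite{Sm}, and compare our operator with a first order `one-way' operator $L$, whose density of states can be computed. The difference of two localized counting functions is a difference of two squared Hilbert--Schmidt norms, as in the index theory of pairs of projections \cite{ASS}. These norms measure how quickly waves change direction.

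The component of $g$ at frequency $\mu$ has size $a=\mu^{-\alpha}$ and exerts a force $\mu a$. Along most rays this force averages out over a time $\mu^{-1}a^{-2/3}$, which reduces it to $\mu a^{4/3}$. This explains the exponent $3/4$. Moreover, components at frequency $2\lambda$ reflect waves. On surfaces this effect is amplified if lower frequencies confine the waves to narrow guides, and this leads to $\alpha_2$.

Both mechanisms are captured by Proposition \ref{prop:av}, which is our main technical result. It is a quantum analogue, for a Hamiltonian that is not differentiable, of the velocity averaging lemmas of \cite{GLPS,DL}. Its proof combines a positive commutator in the relative position of two particles, in the spirit of \cite{PV,JLT}, with Young's method of integration \cite{Yo}. The error terms in the commutator are controlled by the estimate that is being proved.

Section \ref{sec:calc} contains a simple symbolic calculus and Section \ref{sec:av} the averaging estimate. One-way operators are analyzed in Section \ref{sec:one}. Theorems \ref{thm:main} and \ref{thm:counter} are proved in Sections \ref{sec:proof} and \ref{sec:counter}.

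\section{Operators with H\"older continuous symbols}\label{sec:calc}

In Sections \ref{sec:calc}--\ref{sec:proof} we assume $\alpha_n<\alpha<1$. The parameter $h=1/\lambda$ is small, and constants are independent of it. We write $\la x\ra=(1+|x|^2)^{1/2}$ and $D=-i\partial$.

Let $C^{\alpha-1}$ be the space of distributions $f_0+\sum_j\partial_jf_j$ with $f_j\in C^\alpha(\R^n)$. We use the bounds
\begin{equation}\label{eq:prod}
\|ff'\|_{C^{\alpha-1}}\le C\|f\|_{C^\alpha}\|f'\|_{C^{\alpha-1}},\qquad
\|f(\cdot-y)-f\|_{C^{\alpha-1}}\le C|y|\,\|f\|_{C^\alpha}.
\end{equation}
The first one holds because $\alpha>1/2$ \cite[Sec.~2.8]{BCD}. For a symbol $a(X,\zeta)$ put
$$
\Op(a)u(X)=\int\check a(X,v)\,u(X-hv)\,dv,\qquad \check a(X,v)=(2\pi)^{-n}\int e^{iv\cdot\zeta}a(X,\zeta)\,d\zeta .
$$
Let $\Sigma$, respectively $\Sigma'$, consist of the $h$-dependent symbols for which all the functions $\la X\ra^N\la\zeta\ra^N(h\partial_X)^\beta\partial_\zeta^{\gamma}a(\cdot,\zeta)$ are bounded in $C^\alpha$, respectively in $C^{\alpha-1}$, uniformly in $\zeta$ and $h$. Our remainders lie in $\cR=\Op(\Sigma')$. A Littlewood--Paley decomposition shows that $h\Sigma'\subset\Sigma\subset\Sigma'$, and that for $a\in\Sigma'$ the above functions are pointwise $\cO(\lambda^{1-\alpha})$. Hence the kernel of $B\in\cR$ satisfies
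\begin{equation}\label{eq:kernel}
|B(X,X')|\le C_N\,\lambda^{1-\alpha}h^{-n}\la X\ra^{-N}\la (X-X')/h\ra^{-N}.
\end{equation}

Let $a$ be independent of $h$, compactly supported, and smooth in $\zeta$ with values in $C^\alpha$. Put $a_h=\chi(hD_X)a\in\Sigma$, where $\chi\in C_c^\infty$ is real, even and equal to one near zero. We say that the operators in $\Op(a_h)+h\cR$ have \emph{principal symbol} $a$.

\begin{lemma}\label{lem:calc}
If $a,b\in\Sigma$, then $\Op(a)\Op(b)-\Op(ab)$ and $\Op(a)^*-\Op(\bar a)$ belong to $h\cR$. The class $\cR$ is stable under adjoints and under multiplication by $\Op(\Sigma)$. Principal symbols multiply, and an operator with principal symbol $a$ has norm at most $\sup|a|+o(1)$.
\end{lemma}

\begin{proof}
The product and the adjoint correspond to the functions
$$
\int\check a(X,v')\,\check b(X-hv',v-v')\,dv'\qquad\text{and}\qquad\overline{\check a(X-hv,-v)},
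$$
so the first two assertions follow from \eqref{eq:prod}. So does the third, since $a_h-a=\cO(h)$ in $C^{\alpha-1}$. The norm bound is standard for smooth symbols and extends by uniform approximation.
\end{proof}

In the product rules, one of the factors may also be a polynomial in $\zeta$. We call an operator \emph{band-limited} if it is unchanged by left and right multiplication with $\chi(hD)$, for some $\chi\in C_c^\infty$ independent of $h$.

\section{An averaging estimate for the Schr\"odinger equation}\label{sec:av}

Let $d=n-1$. On $L^2(\R^d)$ we consider the selfadjoint operators
$$
H(t)=\lambda\left(\tfrac12|hD|^2-1\right)+\lambda\Op(f(t)).
$$
We assume that $f(t)$ is continuous in $t$ and bounded in $\Sigma$, that $\Op(f(t))$ is band-limited, and that
\begin{equation}\label{eq:small}
\sup_t\int|v|^2\,\|\check f(t,\cdot,v)\|_{L^\infty}\,dv\le\epsilon_0 .
\end{equation}
Let $U(t,s)$ be the propagator of $i\partial_tu=H(t)u$. We write $U_+=U$ and $U_-=\overline U$ (complex conjugate), and $U_\pm(t)=U_\pm(t,0)$. A \emph{solution of type $\pm$} is a family $Z(t)=U(t)ZU_\pm(t)^*$. For any family $Z(t)$ we put
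$$
\delta_{t,s}Z=Z(t)-U(t,s)Z(s)U_\pm(t,s)^*.
$$

Throughout the paper, traces in Schatten norms are multiplied by $h^d$, also for operators on $\R^n$ or $M$. Thus $\|Z\|_1=h^d\Tr|Z|$, $\la Y,Z\ra=h^d\Tr Y^*Z$ and $\|Z\|_2^2=\la Z,Z\ra$. We also use the dual norms
$$
\tn Z=\max\{\|Z\|,\|Z\|_2\},\qquad \|B\|_*=\inf_{B=B_1+B_2}\big(\|B_1\|_1+\|B_2\|_2\big).
$$
On integral kernels $Z(x,x')$ we have the relative position and momentum
$$
y=x-x',\qquad \Xi=D_x\pm D_{x'} .
$$

\begin{proposition}\label{prop:av}
Let $1-2\alpha/3<\theta<2\alpha-1$ and $\epsilon>0$, and let $\epsilon_0$ be small depending on $\alpha,\theta,\epsilon,d$. Let $2\le\mu\le C_0\lambda$, and put $\ell_+=h$ and $\ell_-=1/\mu$. Assume that the kernel of $F(t)$ has spectrum in $\{\mu/2\le|\Xi|\le2\mu\}$ and that $\|\la y/\ell_\pm\ra F(t)\|_2\le1$. Then
\begin{equation}\label{eq:av}
\Big|\int_I\la F(t),Z(t)\ra\,dt\Big|\le A\,\mu^\epsilon\Big(\frac{\ell_\pm}{h\mu}\Big)^{1/2}\Big(|I|^{1/2}\|Z\|_2+\mu^{\theta/2}|I|\Big)
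\end{equation}
for all intervals with $|I|\le1$ and all solutions of type $\pm$ with $\tn Z\le1$. The constant $A$ is independent of $h$ and $\mu$.
\end{proposition}

We will use this in the following form, with $\epsilon_0$ small depending on $\alpha$ and $n$.

\begin{corollary}\label{cor:av}
There is a $\gamma>0$ with the following property. Let $B(t)$ be band-limited. In case $+$, assume that $B(t)$ is bounded in $\cR$. In case $-$, assume that $\|\la y/h\ra^{d+1}B(t)\|_2\le C\lambda^{1-\alpha}$. Then, for $|I|\le1$,
\begin{equation}\label{eq:adm}
\int_IU(t)^*B(t)U_\pm(t)\,dt=B_1+B_2,\qquad\|B_1\|_1\le C|I|^{1+\gamma},\quad\|B_2\|_2\le C|I|^{1/2+\gamma}.
\end{equation}
\end{corollary}

\begin{proof}[Proof of Corollary \ref{cor:av} assuming Proposition \ref{prop:av}]
By duality we have to bound $|\int_I\la B,Z\ra\,dt|$ by $C(|I|^{1/2+\gamma}\|Z\|_2+|I|^{1+\gamma})$ for solutions with $\tn Z\le1$. Decompose $B=\sum_\mu B_\mu$ dyadically in $|\Xi|$.

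In case $+$, $\Xi$ is the frequency of the symbol in $x$, so $\|\la y/h\ra B_\mu\|_2\le C\mu^{1-\alpha}$. The terms with $\mu\le1/|I|$ contribute at most $C|I|^\alpha\|Z\|_2$. For the others we use \eqref{eq:av}, which suffices since $(1+\theta)/2<\alpha$.

In case $-$, functions of $\Xi$ are convolutions in $y$, so
$$
\|\la\mu y\ra B_\mu\|_2\le C(h\mu)^{d/2}\lambda^{1-\alpha}.
$$
If $d\ge2$, then \eqref{eq:av} bounds the term with $B_\mu$ by $C\lambda^{(1+\theta)/2-\alpha+\epsilon}(|I|^{1/2}\|Z\|_2+|I|)$, and the term $\mu=1$ is at most $C|I|\|Z\|_2$. If $d=1$, the terms with $\mu\le\lambda^{2\alpha-1}$ add up to at most $C|I|\|Z\|_2$, and each of the others is at most
$$
C\lambda^{1-\alpha+\epsilon}\,\lambda^{-(2\alpha-1)(1-\theta)/2}\big(|I|^{1/2}\|Z\|_2+|I|\big).
$$
For $\theta$ close to $1-2\alpha/3$ and small $\epsilon$ the power of $\lambda$ is negative, because $\alpha>\alpha_2$ means $2\alpha^2+2\alpha>3$. In both cases we gain a power of $\lambda$, which suffices if $|I|\ge h$. If $|I|\le h$, we use $|I|\|B\|_2\le C|I|^\alpha$.
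\end{proof}

\subsection{Commutators}

The kernel of a solution satisfies $i\partial_tZ=\cL Z$ with $\cL=\cL_0+\sum_\nu\cL_\nu$. Here $\cL_0=\frac h2(D_x^2\mp D_{x'}^2)+\text{const}$, and the selfadjoint operators $\cL_\nu$, $\nu=1,2,4,\ldots$, come from a Littlewood--Paley decomposition $f=\sum f_\nu$ in $x$. Put $\cL'=\sum_{\nu\le\mu}\cL_\nu$.

Fix a length $\ell\ge\ell_\pm$ such that
$$
\sigma:=\frac\ell{h\mu}\ \le\ T:=\mu^{-\theta},
$$
and put $\|w\|_\ell=\|\la y/\ell\ra^{-1}w\|_2$. A \emph{multiplier} is an operator $a(y/\ell,\Xi/\mu)$ on kernels, where $a$ is a Schwartz function and $y$ stands to the left of $\Xi$. Since $[y/\ell,\Xi/\mu]$ is a bounded constant, products and adjoints of multipliers are multipliers. Let $e_j$ be the product Hermite basis of $L^2(\R^{2d})$, let $\cM_j$ be the corresponding multipliers, and put $\|a\|_{(N)}=\sum_j\la j\ra^N|(e_j,a)|$. By $N_0$ we denote a large number depending only on $d$. The exponentials $e^{ic\cdot y}$ and $e^{ic\cdot\Xi}$ act by left and right multiplication with unitary operators. Therefore $\cM_j$ is bounded by $C\la j\ra^{N_0}$ with respect to both $\|\cdot\|$ and $\|\cdot\|_2$.

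For real Schwartz functions $m,\phi$ we abbreviate $m=m(y/\ell)$ and $\Phi=\phi(\Xi/\mu)$, and we define $\cD$ and $\cD'$ by
\begin{equation}\label{eq:D}
[\cL,m\Phi]=[\cL_0+\cL',m]\Phi+\cD,\qquad[\cL,\Phi m\Phi]=\Phi[\cL_0+\cL',m]\Phi+\cD'.
\end{equation}

\begin{lemma}\label{lem:comm}
{\rm(a)} With $\epsilon_1=\epsilon_0+Ch/\ell+C\mu^{-1/4}$ and a constant $C_d$ depending only on $d$,
$$
\|\la y/\ell\ra[\cL',m]w\|_2\le C_d\|m\|_{(N_0)}\,\epsilon_1\sigma^{-1}\big(\|w\|_\ell+\mu^{-1}\|\Xi w\|_\ell\big).
$$

{\rm(b)} The contribution of $\cL_\nu$ to $\cD$ is a sum of boundedly many maps of the form $Z\mapsto\sum_jF_j\,\cM_jZ$, of maps of this form with $F_j$ (in case $-$, its transpose) multiplying from the right, and of their adjoints. The symbols of the $F_j(t)$ have the same frequency support in $x$ as $f_\nu$, and for all $N$,
$$
\sum_j\la j\ra^N\sup_t\|\la y/h\ra F_j(t)\|_2\le C_N\|m\otimes\phi\|_{(N+N_0)}\,\nu^{-\alpha}\min\{\mu,\nu\}(1+\nu\sigma).
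$$
The same holds for $\cD'$, with constants depending on $m$ and $\phi$.
\end{lemma}

\begin{proof}
Let $\tau_1w=w(x-hv,x')$ and $\tau_2w=w(x,x'\pm hv)$, so that $\tau_2=\tau_1e^{ihv\cdot\Xi}$. Let $x''=x'+hv$ in case $+$ and $x''=x'$ in case $-$. Then
$$
\cL_\nu=\lambda\int\big(\check f_\nu(x,v)\tau_1\mp\check f_\nu(x'',v)\tau_2\big)\,dv .
$$

(a) Write $\varphi=\sum_{\nu\le\mu}\check f_\nu(\cdot,v)$ and $m_v=m((y-hv)/\ell)-m(y/\ell)$. Then
$$
[\cL',m]=\lambda\int\Big(m_v\,(\varphi(x)-\varphi(x''))\tau_2+m_v\,\varphi(x)(\tau_1-\tau_2)+(m_v+m_{-v})\varphi(x'')\tau_2\Big)dv,
$$
where the last term is present only in case $-$. Since $|\nabla\varphi|\le C_N\mu^{1-\alpha}\la v\ra^{-N}$, the first term is of order $\mu^{1-\alpha}\le\mu^{-1/4}\sigma^{-1}$. The other two are of order $\sigma^{-1}|v|^2\|\varphi\|_\infty$ and $\sigma^{-1}(\mu\ell)^{-1}|v|^2\|\varphi\|_\infty$, respectively. Shifting the weights costs a power of $\la hv/\ell\ra$, so \eqref{eq:small} gives the claim.

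(b) Write $\check f_\nu(x,v)=\int\hat f_\nu(k,v)e^{ik\cdot x}dk$, $W_1=e^{ik\cdot x}\tau_1$ and $W_2=e^{ik\cdot x''}\tau_2$. Then $\cL_\nu=\lambda\iint\hat f_\nu\,(W_1\mp W_2)\,dk\,dv$. We have $W_2=W_1R$, where $R=e^{-ik\cdot y}e^{ihv\cdot\Xi}$, with an additional factor $e^{-ihk\cdot v}$ in case $-$. With $\Phi_k=\phi((\Xi+k)/\mu)$,
\begin{align*}
[W_1\mp W_2,\Phi]&=W_1(\Phi-\Phi_k)\mp W_2(\Phi-\Phi_{\pm k})\\
&=W_1\big((1-R)(\Phi-\Phi_k)+R\,(2\Phi-\Phi_k-\Phi_{-k})\big),
\end{align*}
where again the last term is present only in case $-$.

The contribution to $\cD$ is $m[\cL_\nu,\Phi]$ if $\nu\le\mu$, and $\cL_\nu m\Phi-(\cL_\nu\Phi m)^*$ if $\nu>\mu$. Move $W_i$ to the left, which shifts the argument of $m$ by $hv/\ell$. We obtain terms of the form $\lambda\iint\hat f_\nu W_i\,a_{k,v}(y/\ell,\Xi/\mu)\,dk\,dv$ and their adjoints, where
$$
\|a_{k,v}\|_{(N)}\le C_N\la v\ra^{C_N}\|m\otimes\phi\|_{(N+N_0/2)}\min\{1,\nu/\mu\}\,(\nu\ell+h\mu).
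$$
Indeed, if $\nu\ell\ge1$, we treat $W_1$ and $W_2$ separately and only use that $\Phi-\Phi_k$ gains $\nu/\mu$. If $\nu\ell<1$, we also use that $1-R$ gains $\nu\ell+h\mu$, and that the second difference gains $(\nu/\mu)^2\le(\nu/\mu)\nu\ell$. Only a fixed number of weights and derivatives is lost here, since bounded translations and modulations and the reordering of $y$ and $\Xi$ preserve each Hermite--Sobolev space.

Now expand $a_{k,v}$ in the Hermite basis and define $F_j$ by $\hat F_j=\lambda\hat f_\nu\,(e_j,a_{k,v})$. By Plancherel, $\|\la y/h\ra F_j\|_2=c\|\la v\ra\hat F_j\|_{L^2}$. Since $\|\la v\ra^N\hat f_\nu\|_{L^2}\le C_N\nu^{-\alpha}$, the bound follows. In $\cD'$ there is merely one more factor $\Phi$, which we also move past $W_i$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:av}}

We may assume that $C_0\lambda$ exceeds all frequencies of $f$. Decreasing $\epsilon$, we may also assume that $(1+\theta)/2+2\epsilon<\alpha$ and that
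\begin{equation}\label{eq:room}
\mu^{3/2-\alpha+2\epsilon}\le\mu^{-\delta}T^{-3/2}\qquad\text{for some }0<\delta\le1/4.
\end{equation}
For fixed $h$, let $A\ge1$ be the smallest constant for which \eqref{eq:av} holds in case $+$ for all $\mu$. It is finite. We put $A_\mu=1+\mu^{-\delta}A$.

\emph{Step 1.} Let $F$ be as in case $+$, with frequency $\nu$. Let $Z'(t)$ be any family with $\tn{Z'(t)}\le1$ and $\|\delta_{t,s}Z'\|_2\le\Lambda|t-s|^{1/2}$, where $\delta_{t,s}$ is of type $+$. We claim that
\begin{equation}\label{eq:young}
\Big|\int_I\la F,Z'\ra\,dt\Big|\le CA\,\nu^{-1/2+2\epsilon}\Big(|I|^{1/2}\sup_t\|Z'(t)\|_2+(\Lambda+\nu^{\theta/2})|I|\Big).
\end{equation}
On each dyadic subinterval of $I$ of generation $k$, let $Z_k$ be the solution that agrees with $Z'$ at the left endpoint. On such a subinterval, $Z_k-Z_{k-1}$ is a solution with $\tn{\cdot}\le2$ and $\|\cdot\|_2\le\Lambda(2^{-k}|I|)^{1/2}$. By \eqref{eq:av}, each generation $k\ge1$ contributes at most $2A\nu^{-1/2+\epsilon}(\Lambda+\nu^{\theta/2})|I|$. We apply \eqref{eq:av} also to $Z_0$. After $\cO(\log\nu)$ generations we have $\|Z'-Z_k\|_2\le\Lambda\nu^{-1/2}$, and \eqref{eq:young} follows.

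\emph{Step 2.} Fix the sign, $\mu$ and $\ell$ as in the previous subsection. Let $\cB$ be the smallest constant such that
$$
\|\delta_{t,s}(\cM_jZ)\|_2\le\cB\,\la j\ra^{2N_0}\big(|t-s|/\sigma\big)^{1/2}\,\tn Z
$$
for all $j,s,t$ and all solutions $Z$. For fixed $h$ it is finite. We claim that for solutions $Y$ and $Z$ with $\tn Z\le1$,
\begin{multline}\label{eq:Dbound}
\Big|\int_I\la Y,\cD Z\ra\,dt\Big|\le C\mu^{-\delta}A\Big(\|m\otimes\phi\|_{(2N_0)}\Big(\frac{|I|}T\Big)^{1/2}\|Y\|_2\\
+\|m\otimes\phi\|_{(3N_0)}(1+\cB)\frac{|I|}T\tn Y\Big),
\end{multline}
and similarly for $\cD'$. We use Lemma \ref{lem:comm}(b). The terms with $\nu\le1/\sigma$ are bounded on Hilbert--Schmidt operators by $C\sigma^{\alpha-1}\le C\mu^{1-\alpha}\le C\mu^{-\delta}/T$, which suffices.

For the other terms we write $\la F_j\cM_jZ,Y\ra=\la F_j,Z'\ra$ with $Z'=Y(\cM_jZ)^*$. For either sign, the increment of $Z'$ of type $+$ equals $Y(t)(\delta_{t,s}\cM_jZ)^*$. Hence \eqref{eq:young} applies. Right multiplications lead in the same way to the products $(\cM_jZ)^*Y$ in case $+$ and to their transposes in case $-$. For adjoints, $Y$ and $Z$ exchange roles. Apart from the norms of $m\otimes\phi$, we obtain the bound
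$$
CA\sum_\nu\sigma\nu^{1/2-\alpha+2\epsilon}\min\{\mu,\nu\}\Big(|I|^{1/2}\|Y\|_2+(\cB\sigma^{-1/2}+\nu^{\theta/2})|I|\,\tn Y\Big).
$$
The sum is dominated by $\nu\approx\mu$, so \eqref{eq:Dbound} follows from \eqref{eq:room} and $\sigma\le T$.

\emph{Step 3.} We show that $\cB\le CA_\mu$. Let $\tn Z\le1$ and $I=[s,t]$. We may assume $|I|\le\sigma$, since otherwise the required bound is trivial. Let $Y$ be the solution that equals $\delta_{t,s}(\cM_jZ)$ at time $t$. Then $\tn Y\le C\la j\ra^{N_0}$ and, by Duhamel's formula,
$$
\|Y\|_2^2=\int_I\la Y,i[\cL,\cM_j]Z\ra\,dt'.
$$
We use \eqref{eq:D}, Lemma \ref{lem:comm}(a), \eqref{eq:Dbound} and the identity
\begin{equation}\label{eq:free}
i[\cL_0,m]=\frac1{2\sigma\mu}\big(\Xi\cdot(\nabla m)(y/\ell)+(\nabla m)(y/\ell)\cdot\Xi\big),
\end{equation}
and find
$$
\|Y\|_2^2\le CA_\mu\Big(\la j\ra^{2N_0}\Big(\frac{|I|}\sigma\Big)^{1/2}\|Y\|_2+\la j\ra^{4N_0}(1+\cB)\frac{|I|}\sigma\Big).
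$$
Thus $\cB^2\le CA_\mu(1+\cB)$, which proves the claim.

\emph{Step 4.} Let $|I|\le T$ and $\tn Z\le1$, and let $\phi$ be supported in a ball of radius $1/10$ with center in $\{1/2\le|\xi|\le2\}$. After a rotation, the center lies on the positive first axis. Put
$$
w=\Phi Z,\qquad E(\ell)=\frac{h\mu}\ell\int_I\|w\|_\ell^2\,dt .
$$
We claim that for every $K\ge2$, if $\epsilon_0$ is small and $\mu$ and $\ell/\ell_\pm$ are large depending on $K$, then
\begin{equation}\label{eq:rec}
E(\ell)\le C_*E(K\ell)+C_KA_\mu^2\big(\|Z\|_2^2+|I|/T\big)\qquad\text{for }\sigma\le|I|,
\end{equation}
where $C_*$ depends only on $\phi$.

Let $\chi\in C_c^\infty$ be equal to one on the unit ball. Put $m(y)=\arctan(y_1)\chi(y/K)^2$ and $r(y)=\la y_1\ra^{-1}\chi(y/K)$. Then $\nabla m=(r^2,0,\ldots,0)+\cO(1/K)$. Smooth cut-offs in $\Xi/\mu$ are bounded for $\|\cdot\|_{K\ell}$. They commute with $r=r(y/\ell)$ in case $+$, and they do so up to $\cO(1/(\mu\ell))$ in case $-$. Hence \eqref{eq:free} and Lemma \ref{lem:comm}(a) give
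$$
\sigma\,\la w,i[\cL_0+\cL',m]w\ra\ge\tfrac14\|rw\|_2^2-CK^{-1}\|w\|_{K\ell}^2\ge\tfrac14\|w\|_\ell^2-C'K^{-1}\|w\|_{K\ell}^2 .
$$
We insert this into
$$
\frac d{dt}\la w,mw\ra=\la w,i[\cL_0+\cL',m]w\ra+\la Z,i\cD'Z\ra
$$
and integrate over $I$. Since $m$ is bounded, Steps 2 and 3 yield \eqref{eq:rec}.

\emph{Step 5.} We iterate \eqref{eq:rec}, starting from a large fixed multiple $\ell_0$ of $\ell_\pm$. After at most $1+\log(C\mu)/\log K$ steps we have $\sigma\ge|I|$, and then $E\le C\|Z\|_2^2$. If $K$ is large depending on $\epsilon$, we obtain
$$
E(\ell_0)\le C\mu^{2\epsilon}A_\mu^2\big(\|Z\|_2^2+|I|/T\big).
$$
We cover the spectrum of $F$ by finitely many functions $\phi$ and use $|\la F,w\ra|\le\|w\|_{\ell_0}$. This gives \eqref{eq:av} for $|I|\le T$ and both signs, with the constant $CA_\mu$, provided that $\mu$ is large. Longer intervals are divided into pieces of length comparable to $T$. For $\mu\le\mu_1$, the bound holds trivially with a constant $C(\mu_1)$. Thus $A\le C(\mu_1)+C\mu_1^{-\delta}A$, and choosing $\mu_1$ large shows that $A$ is bounded independently of $h$. This proves the proposition for both signs. \qed

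\section{One-way operators}\label{sec:one}

We write $X=(t,x)\in\R\times\R^d$ and $\zeta=(\tau,p)$. Let $b=\frac12|p|^2-1+b'(X,p)$, where $b'$ is real, compactly supported, and smooth in $p$ with values in $C^\alpha(\R^n)$. Assume that $b'$ satisfies \eqref{eq:small} with $\epsilon_0/2$. Put $b_h=\frac12|p|^2-1+b_h'$ and $H(t)=\lambda\re\Op(b_h(t))$, so that Section \ref{sec:av} applies. On $L^2(\R^n)$ we consider
$$
L=L_+=D_t+H(t),\qquad L_-=D_t-\overline{H(t)} .
$$
Since $L_\pm=U_\pm(t)D_tU_\pm(t)^*$, we have
\begin{equation}\label{eq:kato}
\sup_t\|(\1(|L_\pm|\le\eta)u)(t)\|_{L^2(\R^d)}\le\eta^{1/2}\|u\|.
\end{equation}
With $a_v(X,p)=(2\pi)^{-1}\int e^{iv\tau}a(X,\tau,p)\,d\tau$ we also have
\begin{equation}\label{eq:rep}
\Op(a)=\int_\R\Op(a_v(t))\,U_\pm(t-hv,t)\,e^{-ihvL_\pm}\,dv .
\end{equation}
These two formulas imply
\begin{equation}\label{eq:low}
\|\Op(a)\1(|L|\le1)\|_2+\|\1(|L|\le1)\Op(a)\|_2\le C\qquad\text{for }a\in\Sigma .
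\end{equation}

We use the classes $\Sigma$ and $\Sigma'$ also for symbols $c(X,p)$, with regularity measured in $X\in\R^n$. Differentiating $\Op(ce^{iwb_h})U(t-h(v-w),t)$ with respect to $w$ gives
\begin{equation}\label{eq:short}
\Op(c)U(t-hv,t)=\Op(ce^{ivb_h})+\int_0^v\Op(r_{v,w})\,U(t-h(v-w),t)\,dw ,
\end{equation}
where $\Op(r_{v,w})=i\Op(ce^{iwb_h})\,hH(t-h(v-w))-i\Op(ce^{iwb_h}b_h)$. If $c\in\Sigma$, then $r_{v,w}\in h\Sigma'$ by the proof of Lemma \ref{lem:calc}. If $c\in\Sigma'$, then $r_{v,w}$ is pointwise $\cO(h^{2\alpha-1})$, with all weights and all derivatives $h\partial_X$ and $\partial_p$. In that case
\begin{equation}\label{eq:rem}
\|\Op(r_{v,w}(t))\|_1+\|\Op(r_{v,w}(t))\|_2\le Ch^{2\alpha-1}\la t\ra^{-2}.
\end{equation}
All these bounds grow at most polynomially in $v$.

\begin{proposition}\label{prop:bs}
There is an $s\in(0,1/2)$ such that for band-limited $B\in\cR$ and all four choices of signs,
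$$
\big\|\la L_\pm\ra^{-s}B\la L_\pm\ra^{-s}\big\|_*\le C .
$$
The constant depends linearly on finitely many seminorms of the symbol of $B$.
\end{proposition}

\begin{proof}
By complex conjugation we may assume that the left sign is $+$.

\emph{Step 1.} Suppose first that $B$ acts on each time slice by an operator $B(t)$, and that \eqref{eq:adm} holds with an additional factor $\la t\ra^{-2}$ for intervals containing $t$. Conjugating with the propagators, we replace $L_\pm$ by $D_t$ and $B$ by $\tilde B=U^*BU_\pm$. Let $\Pi_\eta=\1(|D_t|\le\eta)$ and $1\le\eta\le\eta'$. In $\Pi_\eta\tilde B\Pi_{\eta'}$ we may convolve $\tilde B$ with $\eta'\psi(\eta't)$, provided that $\hat\psi=1$ on $[-2,2]$. We can choose $\psi$ as the convolution of $\1_{[0,1]}$ with a Schwartz function. Then \eqref{eq:adm} allows us to replace $\tilde B$ by $B_1(t)+B_2(t)$ with
$$
\int\|B_1\|_1\,dt\le C(\eta')^{-\gamma},\qquad\int\|B_2\|_2^2\,dt\le C(\eta')^{1-2\gamma}.
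$$
By \eqref{eq:kato}, $\|\Pi_\eta\tilde B\Pi_{\eta'}\|_*\le C(\eta\eta')^{1/2}(\eta')^{-\gamma}$, and likewise with the projections interchanged. Dyadic summation gives the assertion if $1-2s<\gamma$.

\emph{Step 2.} For general $B$ we use \eqref{eq:rep} and \eqref{eq:short}, or its complex conjugate. We may insert factors $\chi(hD_x)$ on both sides, where $\chi=1$ on a large ball, and these commute with $U_\pm$. The remainder in \eqref{eq:short} satisfies \eqref{eq:adm} by \eqref{eq:rem}. So it suffices to verify \eqref{eq:adm} for $B(t)=\chi\Op(c(t))\chi$ with $c\in\Sigma'$. The factor $\la t\ra^{-2}$ comes from the decay of $c$. In case $-$, Corollary \ref{cor:av} applies directly.

In case $+$, write $c=c_0+\partial_tc_1+\operatorname{div}_xc_2$ with $c_i\in\Sigma$. The corollary applies to the first and the last term. For the middle term put $S(t)=\chi\Op(c_1(t)-c_1(t_0))\chi$, where $I=[t_0,t_1]$. Then
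$$
\int_IU^*\,\partial_tS\,U\,dt=(U^*SU)(t_1)-\int_IU^*\,i[H,S]\,U\,dt .
$$
Here $\|S(t_1)\|_2\le C|I|^\alpha$, and $[H(t),S(t)]$ is bounded in $\cR$ by Lemma \ref{lem:calc} in dimension $d$. So the corollary applies again.
\end{proof}

\begin{proposition}\label{prop:ids}
If $a$ is bounded in $\mathcal S(\R^{2n})$, then
$$
\Tr\Op(a)\1(L\le0)=(2\pi h)^{-n}\iint_{\{\tau+b\le0\}}a\,dX\,d\zeta+\cO(h^{1-n}).
$$
\end{proposition}

\begin{proof}
By \eqref{eq:rep},
$$
\Tr\Op(a)e^{ivhL}=h^{-1}\int\Tr_{L^2(\R^d)}\big(\Op(a_v(t))U(t-hv,t)\big)\,dt .
$$
We apply \eqref{eq:short} to $a_v\in\Sigma$, and once more to $r_{v,w}\in h\Sigma'$. The integral of a symbol in $h\Sigma'$ over $(X,p)$ is $\cO(h)$, and the second remainder is $\cO(h^{2\alpha})$ by \eqref{eq:rem}. Since $a_v$ decays rapidly in $v$, we obtain
$$
(2\pi h)^n\Tr\Op(a)e^{ivhL}=\iint a\,e^{iv(\tau+b_h)}\,dX\,d\zeta+\cO\big(h|v|\la v\ra^{-2}\big).
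$$
The error is integrable against $dv/|v|$, so Fourier inversion gives the assertion with $b_h$ instead of $b$. Replacing $b_h$ by $b$ changes the integral by $\iint c\,(b_h-b)\,dX\,dp$, where $c$ is bounded in $C^\alpha$ and decays rapidly. This is $\cO(h)$ by \eqref{eq:prod}.
\end{proof}

\section{The sharp Weyl law}\label{sec:proof}

\subsection{Reduction to a microlocal statement}

Fix a smooth metric on $M$ with Laplacian $\Delta_0$ and volume $dv_0$. We work in $L^2(M,dv_0)$ and in charts in which $dv_0$ is a multiple of Lebesgue measure. Let $hQ_0$ be the operator of the form $\int(h^2|du|_g^2-|u|^2)\rho\,dv_g$. By the variational principle, $N(\lambda^2,-\Delta_{g,\rho})=N(0,Q_0)$.

We first remove the high momenta. Let $\chi_k=\chi(-4^{-k}h^2\Delta_0)$, where $0\le\chi\le1$ is smooth, equals one on $[0,R]$ and vanishes on $[2R,\infty)$, with $R$ large. Put
$$
hQ=\chi_4\,hQ_0\,\chi_4+1-\chi_3 .
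$$
The $\chi_k$ are semiclassical pseudodifferential operators with smooth symbols. So in charts, $hQ-1$ has a principal symbol $q-1$ in the sense of Section \ref{sec:calc}. The function $q$ is a positive multiple of $|\zeta|_g^2-1$ for $|\zeta|_g\le2$, with a factor depending only on $X$, and it is bounded below by a positive constant elsewhere. From now on we suppress cut-offs to charts and errors that are $\cO(h^\infty)$ in trace norm.

\begin{lemma}\label{lem:high}
For small $h$, $N(0,Q+1)\le N(0,Q_0)\le N(0,Q-1)$.
\end{lemma}

\begin{proof}
Let $P$ be $hQ_0$ or $hQ+h$, and let $\Pi=\1(P\le0)$. For large $R$ and a suitable $C$, the operator $P'=P+C\chi_0$ is uniformly coercive on its form domain. Commutators of $\chi_1$ with $C^\alpha$ functions are $\cO(h^\alpha)$, so $\|(P')^{-1/2}[\chi_1,P]\Pi\|\le Ch^\alpha$. The operator $Y=(1-\chi_1)\Pi$ solves $P'Y+Y|P|=[\chi_1,P]\Pi$, whence
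$$
Y=\int_0^\infty e^{-\sigma P'}[\chi_1,P]\Pi\, e^{-\sigma|P|}\,d\sigma .
$$
Thus $\|Y\|\le Ch^\alpha$ and, by the equation, $\|(P')^{1/2}Y\|\le Ch^\alpha$. For $u=\Pi u$ and $u'=(1-\chi_2)Yu$ we obtain
$$
(\chi_2u,P\chi_2u)=(u,Pu)-2\re(u',YPu)+(u',Pu')\le Ch^{2\alpha}\|\chi_2u\|^2 .
$$
Since $\chi_2Q_0\chi_2=\chi_2Q\chi_2$ and $2\alpha>1$, the variational principle gives both inequalities.
\end{proof}

Adding $\pm1$ to $Q$ affects none of the following arguments. We write $Q$ for either of the operators $Q\pm1$, and put $\Pi=\1(Q\le0)$.

\begin{proposition}\label{prop:micro}
In every chart, each point of $\{q=0\}$ has a neighborhood $\mathcal U$ with the following property. If $\Psi=\varphi(hD)\vartheta$ with real smooth functions such that $\vartheta(X)\varphi(\zeta)$ is supported in $\mathcal U$, then
\begin{equation}\label{eq:micro}
\Tr\Psi\Pi\Psi^*=(2\pi h)^{-n}\iint_{\{q\le0\}}\vartheta^2\varphi^2\,dX\,d\zeta+\cO(h^{1-n}).
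\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Proposition \ref{prop:micro}]
Formula \eqref{eq:micro} also holds if $\pm q>0$ on the support of $\vartheta\varphi$, where we allow $\varphi=1$ near infinity. Indeed, by Lemma \ref{lem:calc} there is a selfadjoint $P'$ with $\pm P'\ge c$ and $P'\Psi-\Psi hQ\in h\cR$. Therefore the Hilbert--Schmidt norm of $\Psi\Pi$, respectively of $\Psi(1-\Pi)$, is controlled by that of an element of $h\cR$. By \eqref{eq:kernel}, the error in \eqref{eq:micro} is $\cO(h^{2\alpha-n})$.

Using quadratic partitions of unity, first on $M$ and then in momentum space, we write $1=\sum\Psi^*\Psi$ with finitely many $\Psi$ for which \eqref{eq:micro} holds. Summation gives \eqref{eq:weyl} for $\Tr\Pi$, and Lemma \ref{lem:high} completes the proof.
\end{proof}

\subsection{The local model}

Let $q(X_0,\zeta_0)=0$. After an affine change of coordinates and a multiplication of $Q$ by a positive constant, we have $\zeta_0=(1,0)$ and $q(X_0,\zeta)=\frac12(|\zeta|^2-1)$ for $|\zeta|\le2$. Since $q$ is even in $\zeta$, near $(X_0,\pm\zeta_0)$ we can write
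$$
\tau\pm b(X,\pm p)=g_\pm(X,\zeta)\,q(X,\zeta),\qquad b(X_0,p)=-\sqrt{1-|p|^2},\qquad g_\pm(X_0,\pm\zeta_0)=\pm1 .
$$
We cut off $b-\frac12|p|^2+1=\cO(|p|^4+|X-X_0|^\alpha)$, first to a small ball in $p$ and then to a much smaller ball in $X$. This yields a function $b'$ as in Section \ref{sec:one}, and hence operators $L_\pm$. Cutting off $g_\pm\mp1$ and quantizing, we obtain $G_\pm=\pm1+G_\pm'$ with band-limited $G'_\pm\in\Op(\Sigma)$ and $\|G'_\pm\|\le1/2$. Let $\mathcal U$ be a small product neighborhood of $(X_0,\zeta_0)$ such that none of these cut-offs has an effect on $\mathcal U$ or on its reflection in $\zeta$.

Given $\vartheta_0=\vartheta$ and $\varphi_0=\varphi$, choose cut-offs $\vartheta_j$ and $\varphi_j$, with product supported in $\mathcal U$, that equal one within distance $cj^{-2}$ of the supports of $\vartheta_{j-1}$ and $\varphi_{j-1}$. Only $j\le C\log\lambda$ will occur, and $C_j$ denotes constants that grow polynomially in $j$. Put $\Psi_j^\pm=\varphi_j(\pm hD)\vartheta_j$. By Lemma \ref{lem:calc},
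\begin{equation}\label{eq:inter}
B_j^\pm:=L_\pm\Psi_j^\pm-\Psi_j^\pm G_\pm Q\in\cR ,
\end{equation}
with seminorms at most $C_j$. We split
\begin{equation}\label{eq:split}
B_j^\pm=B_j^\pm\Psi_{j+1}^++B_j^\pm\Psi_{j+1}^-+F_j^\pm .
\end{equation}
In the first two terms, $B_j^\pm$ may be replaced by a band-limited operator, so Proposition \ref{prop:bs} applies. The last term describes scattering between transversal directions. We estimate it by an induction on scales, in the spirit of the nonlinear Loomis--Whitney inequality \cite{BCW}.

\begin{lemma}\label{lem:far}
Let $\epsilon>0$, $\eta,\eta'\ge1$ and $\bar\eta=\max\{\eta,\eta',\lambda^{1-\alpha}\}$. Then
$$
\big\|\1(|L_\pm|\le\eta)\,F_j^\pm\,e^{-|Q|/\eta'}\big\|_2^2\le C_\epsilon\,\lambda^{1-2\alpha+\epsilon}\,\eta\bar\eta .
$$
\end{lemma}

\begin{proof}
We drop the indices and let $K$ be a small power of $\lambda$. Let $Z=\1(|L|\le\eta)Ye^{-|Q|/\eta'}$ with $\Tr Y^*Y=1$. We have to show $|\Tr F^*Z|^2\le CK^C\lambda^{n-2\alpha}\eta\bar\eta$.

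We have $F=-\Psi_jGQ(1-\Psi^+_{j+1}-\Psi^-_{j+1})$. So $F$ only connects bounded momenta $\zeta'$ to momenta $\zeta$ in the support of $\varphi_j(\pm\,\cdot)$ with $|\zeta-\zeta'|,|\zeta+\zeta'|\ge c(\log\lambda)^{-2}$. By a partition of unity into $K^C$ pieces, we may replace $Z$ by $\Gamma=\Phi Z\Phi'$, where $\Phi$ and $\Phi'$ localize to balls of radius $K^{-4}$ around such points $(X_1,\zeta)$ and $(X_1,\zeta')$. Put
$$
E(\ell,\Gamma)=\iint_{|X-X'|\le\ell}|\Gamma(X,X')|^2\,dX\,dX' .
$$
By \eqref{eq:kernel} it suffices to prove, for $\ell=hK^5$, that
\begin{equation}\label{eq:lw}
E(\ell,\Gamma)\le CK^C\ell^2\eta\bar\eta .
\end{equation}

The operators $\Phi$ and $\Phi'$ and their commutators with $L$ and $Q$ have negligible kernels at distances $\ge hK^5$, and the commutators have norm at most $K^C\lambda^{1-\alpha}$. So \eqref{eq:kato} gives, for $\ell\ge hK^5$,
\begin{equation}\label{eq:one}
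E(\ell,\Gamma)+\bar\eta^{-2}E(\ell,L\Gamma)+\bar\eta^{-2}E(\ell,\Gamma Q)\le CK^C\ell\eta .
\end{equation}
This proves \eqref{eq:lw} for $\ell\ge1/\bar\eta$, so we may assume $h\bar\eta\le1$. If $|q|\ge1/K$ at one of the two points, we divide $\Phi$ by the symbol of $hL$, or $\Phi'$ by that of $hQ$. By Lemma \ref{lem:calc} this gains a factor $K^C(h\bar\eta)^2$ over \eqref{eq:one}, which suffices.

Otherwise both momenta lie close to the ellipsoid $\{q(X_1,\cdot)=0\}$. Let $v_1$ be the $\zeta$-gradient of the symbol of $hL$ at the first point and $v_2$ that of $q$ at the second. Then $|v_1\wedge v_2|\ge c(\log\lambda)^{-2}$. Let $\chi\in C_c^\infty(\R^n)$ be nonnegative and equal to one on the unit ball, and put
$$
\chi_K(y)=K^{-2}\iint_{[0,K]^2}\chi(y+s_1v_1+s_2v_2)\,ds_1\,ds_2\le K^{-2}(\log\lambda)^C .
$$
We have $\chi-\chi_K=v_1\cdot\nabla m_1+v_2\cdot\nabla m_2$, where the $m_i$ are supported in $\{|y|\le CK\}$ and are $\cO(K)$ with all derivatives. We evaluate these functions at $(X-X')/\ell$. On $\Gamma$, the operator $i\ell[L,m_1]$ acts as $v_1\cdot\nabla m_1$, up to an error of relative size $K(K^{-4\alpha}+h/\ell)\le2K^{-2}$. Up to a sign, the same holds for $Q$, acting in $X'$, with $m_2$ and $v_2$. We pair these identities with $\Gamma$ and use the Cauchy--Schwarz inequality and \eqref{eq:one}. This gives
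$$
E(\ell,\Gamma)\le K^{-2}(\log\lambda)^CE(CK\ell,\Gamma)+CK^C\ell^3\bar\eta^2\eta .
$$
For $\ell\le1/\bar\eta$ the last term is acceptable. A bounded number of iterations leads from $\ell=hK^5$ to $\ell\ge1/\bar\eta$ and proves \eqref{eq:lw}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:micro}}

Let $s$ be as in Proposition \ref{prop:bs}, and put $\mathbf L=L_+\oplus L_-$ and $\mathbf\Psi_j=(\Psi_j^+,\Psi_j^-)$.

\emph{Step 1.} Let $\eta\ge1$ and $S=e^{-|Q|/\eta}$. We claim that
\begin{equation}\label{eq:good}
\|\la\mathbf L/\eta\ra^s\mathbf\Psi_1Su\|\le C\|u\|
\end{equation}
for all $u$ in a subspace of codimension at most $C\eta^{2s-1}h^{-d}$.

Put $\eta_j=2^j\eta$ and $u_j=\la\mathbf L/\eta_j\ra^s\mathbf\Psi_jSu$. Since $\|QS\|\le\eta$, \eqref{eq:inter} shows that $\|u_j\|\le C_j\|u\|$ if $\eta_j\ge\lambda^{1/3}$. For smaller $j$ we use \eqref{eq:split}. The part of $F_j$ with range in $\{|\mathbf L|>\lambda^{1/2}\}$ contributes at most $C_j\lambda^{-1/4}\lambda^{1-\alpha}\|u\|\le C_j\|u\|$. Therefore
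$$
\|u_j\|\le C_j\|u\|+\|\mathcal K_ju_{j+1}\|+\|\mathcal K_j'u\|,
$$
where, in matrix notation,
$$
\mathcal K_j=\eta_j^{-1}\la\mathbf L/\eta_j\ra^{s-1}B_j\la\mathbf L/\eta_{j+1}\ra^{-s},\qquad
\mathcal K_j'=\eta_j^{-1}\la\mathbf L/\eta_j\ra^{s-1}\1(|\mathbf L|\le\lambda^{1/2})F_jS .
$$
Proposition \ref{prop:bs} gives $\|\mathcal K_j\|_*\le C_j\eta_j^{2s-1}$. Lemma \ref{lem:far} and $\alpha>3/4$ give $\|\mathcal K_j'\|_2\le C\eta_j^{-1/2}$. So both operators have at most $C_j\eta_j^{2s-1}h^{-d}$ singular values larger than $1/2$. After imposing that many linear conditions on $u$, we have $\|u_j\|\le C_j\|u\|+\frac12\|u_{j+1}\|$. Since $C_j$ grows polynomially, iteration proves the claim.

\emph{Step 2.} Let $\Theta_\eta=e^{-|L|/\eta}B_0^+e^{-|Q|/\eta}$. We claim that
\begin{equation}\label{eq:theta}
\|\Theta_\eta\|_*\le C\eta^{2s}+C\min\{\lambda^{-1/9}\eta,\lambda\}\qquad\text{for }\eta\ge1 .
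\end{equation}
By \eqref{eq:inter}, $\|\Theta_\eta\|\le C\eta$. So the restriction of $\Theta_\eta$ to the orthogonal complement of the subspace from Step 1 has $\|\cdot\|_1\le C\eta^{2s}$. On the subspace itself we use \eqref{eq:split}. The first two terms contribute $C\eta^{2s}$, by Proposition \ref{prop:bs} and \eqref{eq:good}. The last term contributes at most $C\lambda^{1-3\alpha/2+\epsilon}\eta$ by Lemma \ref{lem:far}, and at most $C\lambda$ by \eqref{eq:kernel}.

\emph{Step 3.} We show that $Y=\1(L>1)\Psi\Pi$ satisfies $\|Y\|_2\le C$. With $G'=G_+'$ and $Y'=\1(L>1)\Psi G'\Pi$, formula \eqref{eq:inter} reads $LY+Y|Q|=Y'Q+\1(L>1)B_0^+\Pi$. Hence
\begin{equation}\label{eq:lyap}
Y=\int_0^\infty e^{-\sigma|L|}Y'Qe^{-\sigma|Q|}\,d\sigma+\int_0^\infty\1(L>1)\Theta_{1/\sigma}\Pi\,d\sigma .
\end{equation}
The second integral has $\|\cdot\|_*\le C$. This follows from \eqref{eq:theta} for $\sigma\le1$, and from the exponential decay due to $L>1$ for $\sigma\ge1$. In the spectral representation, the first integral multiplies $Y'$ by a function of modulus at most one. So its norm $\|\cdot\|_2$ is at most
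$$
\|Y'\|_2\le\tfrac12\|Y\|_2+\|\Psi\|\,\|\1(L>1)G'\1(L\le1)\|_2+\|[\Psi,G']\|_2 .
$$
The last term is bounded since $[\Psi,G']\in h\cR$. For the middle term, by \eqref{eq:low} it suffices to consider
$$
Y''=\1(L>1)G'\1(L<-1)=\int_0^\infty\1(L>1)e^{-\sigma|L|}[L,G']e^{-\sigma|L|}\1(L<-1)\,d\sigma .
$$
Since $[L,G']\in\cR$, Proposition \ref{prop:bs} gives $\|Y''\|_*\le C$. Then $\|Y''\|_2^2\le C\tn{Y''}$, so $\|Y''\|_2\le C$. Pairing \eqref{eq:lyap} with $Y$ now yields $\|Y\|_2^2\le\frac12\|Y\|_2^2+C\|Y\|_2+C$, as claimed.

\emph{Step 4.} Let $\Pi_L=\1(L\le0)$. By Step 3 and \eqref{eq:low}, $\|(1-\Pi_L)\Psi\Pi\|_2\le C$. Reversing the signs of $L$ and $Q$, we obtain in the same way $\|\Pi_L\Psi(1-\Pi)\|_2\le C$. Consequently,
$$
\Tr\Psi\Pi\Psi^*-\Tr\Psi\Psi^*\Pi_L=h^{-d}\big(\|(1-\Pi_L)\Psi\Pi\|_2^2-\|\Pi_L\Psi(1-\Pi)\|_2^2\big)=\cO(h^{1-n}).
$$
The symbol of $\Psi\Psi^*$ is $\vartheta^2\varphi^2+\cO(h)$ in $\mathcal S$, and $\tau+b$ has the same sign as $q$ on $\mathcal U$. So \eqref{eq:micro} follows from Proposition \ref{prop:ids}. \qed

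\section{Violation of the sharp Weyl law}\label{sec:counter}

The counterexamples have too many eigenvalues in short intervals.

\begin{proposition}\label{prop:ex}
Let $\alpha<\alpha_2$ if $n=2$, and $\alpha<2/3$ if $n\ge3$. Let $D\subset\R^n$ be an open cube. There is an $\epsilon>0$ such that for large $\lambda$ there are smooth metrics $g_\lambda$, Euclidean outside a compact subset of $D$ and converging to the Euclidean metric in $C^\alpha$, numbers $E=\lambda^2(1+o(1))$, and at least $c\lambda^{n-1+\epsilon}$ functions $v\in H^2_0(D)$ with
$$
\|(\Delta_{g_\lambda}+E)v\|=o(\lambda).
$$
These functions lie within distance $o(1)$ of distinct members of an orthonormal system.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:counter} assuming Proposition \ref{prop:ex}]
Start from a smooth metric that is flat on a ball, and choose disjoint cubes $D_k$ in this ball. Let $\alpha^{(k)}$ increase to $\alpha_2$, respectively to $2/3$. On $D_k$ we use the metric $g_{\lambda_k}$, where $\lambda_k$ is so large that the perturbation is at most $2^{-k}$ in $C^{\alpha^{(k)}}$ and that there are at least $k\lambda_k^{n-1}$ functions $v$. The resulting metric $g$ has the required regularity. For large $\lambda_k$, the projection $\1(|\Delta_g+E_k|\le\lambda_k)$ maps each member of the orthonormal system to a vector of norm at least $1/2$. So its rank is at least $k\lambda_k^{n-1}/4$, whereas \eqref{eq:weyl} would make it $\cO(\lambda_k^{n-1})$.
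\end{proof}

\subsection{Proof of Proposition \ref{prop:ex} for surfaces}

We superpose $J$ families of parallel waveguides with different directions, and put a reflecting grating on each family. Let $K=\lambda^\epsilon$ with small $\epsilon$, and set
$$
\mu=\lambda^{2\alpha_2-1},\qquad J=\Big\lfloor\frac\lambda{K^{20}\mu}\Big\rfloor,\qquad\Omega=\frac{\lambda\mu}J\approx K^{20}\mu^2,\qquad V_0=K^4\mu^2,\qquad\kappa=K^{22}.
$$
Let $\mathbf e_j$ be the unit vector in the direction $(1,j/J)$, and put, for $X=(t,x)$,
$$
V=V_0\sum_{j=1}^J\pm\cos\big(\mu(x-jt/J)\big),\qquad W=2\lambda\kappa\sin(\kappa t/K)\sum_{j=1}^J\pm\cos(2k_j\mathbf e_j\cdot X).
$$
The numbers $k_j$, with $k_j^2=\lambda^2+\cO(V_0)$, will be determined in Step 1. By Hoeffding's inequality on a fine net, we can choose the signs, first in $V$ and then in $W$, so that both sums are $\cO(\sqrt{J\log\lambda})$ on $D$. For $V$ this then holds on $\R^2$, by periodicity.

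Let $g_\lambda=(1-\lambda^{-2}\chi_D(V+W))(dt^2+dx^2)$, where $\chi_D\in C_c^\infty(D)$ equals one on a smaller square $D'$. Since $2\alpha_2^2+2\alpha_2=3$, the $C^\alpha$ norm of the perturbation is at most
$$
K^C\big(\lambda^{-3/2}\mu^{3/2+\alpha}+\lambda^{\alpha-1/2}\mu^{-1/2}\big)=K^C\big(\mu^{\alpha-\alpha_2}+\lambda^{\alpha-\alpha_2}\big),
$$
which tends to zero. It suffices to construct quasimodes of $P+W$ supported in $D'$, where $P=-\Delta+V-\lambda^2$.

\emph{Step 1.} We construct guided waves. Fix $j$ and a line $x-jt/J=x_0$ on which the $j$-th term of $V$ is minimal. In the variables $s=\mu t/J$ and $z=K\mu(x-jt/J-x_0)$,
$$
V=-V_0\cos(z/K)+V_0\sum_{i\ne j}\pm\cos\big(z/K-(i-j)s\big).
$$
We look for waves $e^{ik\mathbf e_j\cdot X}w$ with $k\approx\lambda$, where $w=\sum_{|l|\le CJ}w_l(z)e^{ils}$ and $w_l\in\mathcal S(\R)$. Put $c_j=(1+j^2/J^2)^{1/2}$, and let $\psi_0>0$ be the ground state of $c_j^2D_z^2+z^2/2$, with eigenvalue $e_0$. Then $P$ acts on $w$ as
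$$
k^2-\lambda^2-V_0+K^2\mu^2e_0+P_0+P_1,
$$
where
$$
P_0w=K^2\mu^2\big(c_j^2D_z^2+z^2/2-e_0\big)w_0+\frac{2k\mu}{c_jJ}\sum_{l\ne0}l\,w_le^{ils}.
$$
The operator $P_1$ consists of the sum over $i\ne j$, the anharmonic part of $-V_0\cos(z/K)$, the oscillator acting on the modes $l\ne0$, and the terms of $\partial_t^2$ that contain $\partial_s$.

We invert $P_0$ on the complement of $\psi_0$ and use the seminorms $|w_0|+K^3\sum_{l\ne0}|w_l|$, where $|\cdot|$ runs through the Schwartz seminorms. Then $P_0^{-1}P_1$ gains a factor $K^{-1}$, with a loss of finitely many seminorms. Indeed, the sum over $i\ne j$ couples each pair of modes with strength $V_0$. It therefore contributes $K^{-3}V_0/(K\mu)^2=K^{-1}$ to the mode zero, and $\cO(K^3V_0\Omega^{-1}\log\lambda)$ to the other modes. The remaining terms contribute $\cO(K^{-2})$.

Hence finitely many steps of the Rayleigh--Schr\"odinger series produce $w=\psi_0+\cO(K^{-1})$ and an eigenvalue of $P_0+P_1$ of size $\cO(K\mu^2)$, with an error $\cO(\lambda^{-10})$. Both depend continuously on $k$. By the intermediate value theorem there is a $k_j$ with $k_j^2=\lambda^2+\cO(V_0)$ such that $u=e^{ik_j\mathbf e_j\cdot X}w$ satisfies $Pu=\cO(\lambda^{-10})$. The equation for the $l$-th mode shows that
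\begin{equation}\label{eq:tail}
|w_l|\le CV_0/(\Omega|l|)\le CK^{-16}/|l|\qquad\text{for }l\ne0 .
\end{equation}
The same iteration yields $w'=\cO(\mu^{-2})$ and a number $c'=1+\cO(K^{-1})$ with
\begin{equation}\label{eq:solve}
P\big(e^{ik_j\mathbf e_j\cdot X}w'\big)=e^{ik_j\mathbf e_j\cdot X}\bar w-c'u+\cO(\lambda^{-10}).
\end{equation}

\emph{Step 2.} The grating binds a state at a zero of its amplitude, as in the model of Jackiw and Rebbi \cite{JR}. Let $v_0=a(t)u+\overline{a(t)u}$, and write $Wv_0=f_0+f+\overline{f_0+f}$. Here
$$
f_0=\pm\lambda\kappa\sin(\kappa t/K)\,\bar a\,e^{ik_j\mathbf e_j\cdot X}\bar w
$$
is the resonant term. The function $f$ is the sum of the terms $\pm\lambda\kappa\sin(\kappa t/K)e^{\pm2ik_i\mathbf e_i\cdot X}au$, except for the one with $e^{-2ik_j\mathbf e_j\cdot X}$. We choose $a$ such that
$$
2i\,(k_j/c_j)\,\partial_ta=\pm\lambda\kappa\,c'\sin(\kappa t/K)\,\bar a .
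$$
With a suitable constant phase $\varphi$ and some $\gamma\approx1$, a solution is
$$
a=e^{i\varphi}\exp\big(-\gamma K(1-\cos(\kappa t/K))\big).
$$
We cut it off to one of its bumps, which creates an error $\cO(\lambda^{-\infty})$, and normalize so that $\|v_0\|=1$.

Let $v_1$ be obtained from $f_0$ by replacing $\bar w$ with $w'$. Then $\|v_1\|\le K^C\lambda\mu^{-2}$. Since $\mu^2\ge\lambda^{5/4}$, we conclude from \eqref{eq:solve} that
\begin{equation}\label{eq:res}
\|P(au-v_1)+f_0\|\le K^C(\mu+\lambda^2\mu^{-2})=o(\lambda).
\end{equation}

\emph{Step 3.} It remains to remove $f$. Put $\Lambda=(-\Delta-\lambda^2)/\Omega$. We claim that, for $r,r'\ge1$,
$$
\|\1(|\Lambda|\le r)\,V\,\1(|\Lambda|\le r')\|\le CV_0\sqrt{rr'\log\lambda}.
$$
If $\max\{r,r'\}\ge cJ$, this follows from the bound on $\|V\|_\infty$. Otherwise, with $c$ small, any two frequencies $\xi$ and $\xi\pm\mu(-i/J,1)$ that are coupled have first components of modulus at least $\lambda/2$. The value of $\Lambda$ at the second frequency is then monotone in $i$, with increments bounded below. The claim follows from the Schur test.

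Dyadic summation gives $\|\la\Lambda\ra^{-1/2}V\la\Lambda\ra^{-1/2}\|\le K^{-15}\Omega$. So the compression of $P$ to $\{|\Lambda|>1\}$ can be inverted by a Neumann series. We obtain a function $v_2$ with
\begin{equation}\label{eq:v2}
\begin{gathered}
\|\la\Lambda\ra^{1/2}v_2\|\le C\Omega^{-1}\|\la\Lambda\ra^{-1/2}f\|,\\
\|Pv_2-f\|\le\|\1(|\Lambda|\le1)f\|+CK^{-15}\|\la\Lambda\ra^{-1/2}f\|.
\end{gathered}
\end{equation}

Consider the term of $f$ with $e^{-2ik_i\mathbf e_i\cdot X}$, $i\ne j$. We have
$$
|k_j\mathbf e_j-2k_i\mathbf e_i|^2-\lambda^2=2k_ik_j|\mathbf e_i-\mathbf e_j|^2+\cO(V_0)\approx\Omega\, l_i,\qquad l_i:=K^{20}|i-j|^2 .
$$
Up to $\cO(\lambda^{-\infty})$, the frequencies due to the dependence on $z$ are orthogonal to $\mathbf e_j$ and $\cO(K^2\mu)$, and those of the envelopes are $\cO(K^{23})$. They change $\Lambda$ by $\cO(K^2|i-j|)$. The factor $e^{ils}$ changes $\Lambda$ by $\cO(|l|)$. So the modes with $|l|\le cl_i$ lie in $\{\Lambda\ge cl_i\}$. By \eqref{eq:tail} and orthogonality, the other modes have relative norm at most $CK^{-16}l_i^{-1/2}$. The terms with $e^{+2ik_i\mathbf e_i\cdot X}$ lie in $\{\Lambda\ge K^{20}J^2\}$. Summing over $i$, we find
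$$
\|\la\Lambda\ra^{-1/2}f\|+K^{16}\|\1(|\Lambda|\le1)f\|\le C\lambda\kappa K^{-10}\log\lambda .
$$
By \eqref{eq:v2}, $\|Pv_2-f\|\le C\lambda K^{-3}\log\lambda=o(\lambda)$.

\emph{Step 4.} Take $v_0$ centered in the middle half of $D'$. Let $v$ be the product of $v_0-2\re(v_1+v_2)$ with a fixed cut-off that is supported in $D'$ and equals one near this middle half. The corrections have norm $\cO(K^C\lambda\mu^{-2})=o(1)$, and their gradients are $o(\lambda)$. Moreover, on $D'$,
$$
\|W(v_1+v_2)\|\le K^C\lambda\,(\lambda/\mu)^{1/2}\,\lambda\mu^{-2}=o(\lambda),
$$
because $2\alpha_2-1>3/5$. Together with \eqref{eq:res} and Step 3, this gives $\|(P+W)v\|=o(\lambda)$.

There are $J$ directions, about $\mu$ lines for each direction and about $\kappa/K$ bumps on each line. This gives at least $c\lambda K$ functions. The inner products of the corresponding $v_0$ are $\cO(\lambda^{-\infty})$, since they are separated in frequency for different $j$ and in space for equal $j$. So they are close to an orthonormal system. This proves the proposition for $n=2$, with $E=\lambda^2$. \qed

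\subsection{Proof of Proposition \ref{prop:ex} in higher dimensions}

Here we bend waveguides of the type used in \cite{SS} into spheres. Let $K=\lambda^\epsilon$, $r=\lambda^{-3/4}$, $R=\lambda^{-1/4}/K$ and $a=r/R$. In each of $cR^{-n}$ disjoint balls of radius $3R$ in $D$, we use a metric $d\varrho^2+w(\varrho)^2g_{\mathbb S^{n-1}}$ in polar coordinates. Select $cR/r$ integers $l$ for which the radii $\varrho_l=\sqrt{l(l+n-2)}/\lambda$ lie in $[R,2R]$ and are at least $5r$ apart. Put
$$
w(\varrho_l+s)=\varrho_l\,(1-as^2/r^2)\qquad\text{for }|s|\le r,
$$
and interpolate so that $w(\varrho)=\varrho$ at distance $\ge2r$ from these radii. The $C^\alpha$ norm of the perturbation is $\cO(ar^{-\alpha})$, which tends to zero if $\alpha<2/3$ and $\epsilon$ is small.

On the shell $|s|<r$, the restriction of the Laplacian to spherical harmonics of degree $l$ is unitarily equivalent to an operator
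$$
-\partial_s^2+\lambda^2(1-as^2/r^2)^{-2}+\cO(a/r^2)
$$
that does not depend on $l$. Let $E=\lambda^2(1+o(1))$ be its lowest Dirichlet eigenvalue on $(-r,r)$. Since $\lambda^2r^2a=K$, Agmon's estimate shows that the eigenfunction and its derivative are $\cO(\lambda^{-\infty})$ for $|s|\ge r/2$. Cutting it off, we obtain quasimodes with error $\cO(\lambda^{-\infty})$. Each shell carries at least $c(\lambda R)^{n-2}$ orthogonal ones, so their total number is at least
$$
c\,R^{-n}\,(R/r)\,(\lambda R)^{n-2}=cK\lambda^{n-1}.
$$
This completes the proof. \qed

\begin{thebibliography}{GLPS}

\bibitem[Av]{Av} V. G. Avakumovi\'c, \emph{\"Uber die Eigenfunktionen auf geschlossenen Riemannschen Mannigfaltigkeiten}, Math. Z. \textbf{65} (1956).

\bibitem[ASS]{ASS} J. Avron, R. Seiler, B. Simon, \emph{The index of a pair of projections}, J. Funct. Anal. \textbf{120} (1994).

\bibitem[BCD]{BCD} H. Bahouri, J.-Y. Chemin, R. Danchin, \emph{Fourier analysis and nonlinear partial differential equations}, Springer, 2011.

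\bibitem[BCW]{BCW} J. Bennett, A. Carbery, J. Wright, \emph{A non-linear generalisation of the Loomis--Whitney inequality and applications}, Math. Res. Lett. \textbf{12} (2005).

\bibitem[BI]{BI} M. Bronstein, V. Ivrii, \emph{Sharp spectral asymptotics for operators with irregular coefficients. I. Pushing the limits}, Comm. Partial Differential Equations \textbf{28} (2003).

\bibitem[CZ]{CZ} C. Castro, E. Zuazua, \emph{Concentration and lack of observability of waves in highly heterogeneous media}, Arch. Ration. Mech. Anal. \textbf{164} (2002).

\bibitem[DL]{DL} R. J. DiPerna, P.-L. Lions, \emph{Global weak solutions of Vlasov--Maxwell systems}, Comm. Pure Appl. Math. \textbf{42} (1989).

\bibitem[FS]{FS} R. L. Frank, J. Sabin, \emph{Sharp Weyl laws with singular potentials}, Pure Appl. Anal. \textbf{5} (2023).

\bibitem[GLPS]{GLPS} F. Golse, P.-L. Lions, B. Perthame, R. Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. \textbf{76} (1988).

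\bibitem[Ho]{Ho} L. H\"ormander, \emph{The spectral function of an elliptic operator}, Acta Math. \textbf{121} (1968).

\bibitem[HS]{HS} X. Huang, C. D. Sogge, \emph{Weyl formulae for Schr\"odinger operators with critically singular potentials}, Comm. Partial Differential Equations \textbf{46} (2021).

\bibitem[HWZ]{HWZ} X. Huang, X. Wang, C. Zhang, \emph{Weyl laws for Schr\"odinger operators on compact manifolds with boundary}, arXiv:2409.05252.

\bibitem[HZ]{HZ} X. Huang, C. Zhang, \emph{Pointwise Weyl laws for Schr\"odinger operators with singular potentials}, Adv. Math. \textbf{410} (2022).

\bibitem[Iv]{Iv} V. Ivrii, \emph{Sharp spectral asymptotics for operators with irregular coefficients}, Int. Math. Res. Not. (2000), no. 22.

\bibitem[JLT]{JLT} P.-E. Jabin, H.-Y. Lin, E. Tadmor, \emph{Commutator method for averaging lemmas}, Anal. PDE \textbf{15} (2022).

\bibitem[JR]{JR} R. Jackiw, C. Rebbi, \emph{Solitons with fermion number $1/2$}, Phys. Rev. D \textbf{13} (1976).

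\bibitem[Le]{Le} B. M. Levitan, \emph{On the asymptotic behavior of the spectral function of a self-adjoint differential equation of the second order}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{16} (1952).

\bibitem[Me]{Me} G. M\'etivier, \emph{Valeurs propres de probl\`emes aux limites elliptiques irr\'eguliers}, Bull. Soc. Math. France M\'em. \textbf{51--52} (1977).

\bibitem[PV]{PV} F. Planchon, L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

\bibitem[Sm]{Sm} H. F. Smith, \emph{Spectral cluster estimates for $C^{1,1}$ coefficients}, Amer. J. Math. \textbf{128} (2006).

\bibitem[SS]{SS} H. F. Smith, C. D. Sogge, \emph{On Strichartz and eigenfunction estimates for low regularity metrics}, Math. Res. Lett. \textbf{1} (1994).

\bibitem[Yo]{Yo} L. C. Young, \emph{An inequality of the H\"older type, connected with Stieltjes integration}, Acta Math. \textbf{67} (1936).

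\bibitem[Z1]{Z1} L. Zielinski, \emph{Sharp spectral asymptotics and Weyl formula for elliptic operators with non-smooth coefficients}, Math. Phys. Anal. Geom. \textbf{2} (1999).

\bibitem[Z2]{Z2} L. Zielinski, \emph{Semiclassical distribution of eigenvalues for elliptic operators with H\"older continuous coefficients, part I: non-critical case}, Colloq. Math. \textbf{99} (2004).

\end{thebibliography}

\end{document}
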